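\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
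\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Hilbert schemes of points and motivic universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class of the Hilbert scheme of points $\Hilb^d(\Af^n)$ in the Grothendieck ring of varieties is in general not a polynomial in the class $\LL$ of the affine line. Likewise, the number of ideals of codimension $d$ in $\FF_q[x_1,\dots,x_n]$ is in general not a polynomial in $q$, even on residue classes. More precisely, we show that the punctual Hilbert schemes span, over $\QQ(\LL)$, the whole Grothendieck ring of schemes of finite type over $\ZZ$. It follows that $\Hilb^d(\CC^n)$ can have odd rational cohomology, and that every simple Hodge structure coming from a smooth projective variety over $\overline{\QQ}$ occurs, up to a Tate twist, in the cohomology of some $\Hilb^d(\CC^n)$.
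\end{abstract}
\maketitle

\section{Introduction}

Let $\Hilb^d(\Af^n)$ be the Hilbert scheme of $d$ points of affine $n$-space. Let $H_{n,d}\subset\Hilb^d(\Af^n)$ be the punctual Hilbert scheme, which parametrizes the subschemes supported at the origin. Ellingsrud and Str{\o}mme \cite{ES} showed that for $n=2$ both spaces are paved by affine spaces. Hence their classes in the Grothendieck ring of varieties are polynomials in $\LL=[\Af^1]$, their numbers of $\FF_q$-points are polynomials in $q$, and their odd cohomology vanishes. The problem treated here is whether these three properties persist in all dimensions.

The known computations point towards a positive answer. Behrend, Bryan and Szendr\H{o}i \cite{BBS} found that the virtual motive of $\Hilb^d(\Af^3)$ is a Laurent polynomial in $\LL^{1/2}$. Graffeo, Monavari, Moschetti and Ricolfi \cite{GMMR} computed $[H_{n,d}]$ for $d\leq 8$ and all $n$, and obtained polynomials in $\LL$. Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY} proved that in the limit $n\to\infty$ the Hilbert scheme has the cohomology of an infinite Grassmannian.

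On the other hand, individual pieces of the Hilbert scheme are complicated. Erman \cite{Erman} proved Murphy's law for Hilbert function strata. Jelisiejew \cite{Jel} proved it up to retraction for the Hilbert scheme of points of $\Af^{16}$. Farkas, Pandharipande and Sammartano \cite{FPS} constructed irrational components. These results do not decide whether the total class is a polynomial, because a complicated stratum may cancel against its complement, as every projective variety does inside a projective space. The same obstacle is familiar from Higman's conjecture on the number of groups of order $p^n$ \cite{Higman,dSVL}. To our knowledge, it was not known whether any $[H_{n,d}]$ or $[\Hilb^d(\Af^n)]$ fails to be a polynomial in $\LL$.

We show that all three properties fail. The article is divided into Part I (Universality) and Part II (Applications), which we now describe.

\section*{Part I (Universality)}

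Let $\bK$ be the Grothendieck ring of schemes of finite type over $\ZZ$ (Definition \ref{def-K}). An identity in $\bK$ gives an identity in the Grothendieck ring of complex varieties, and an identity of point counts over every finite field.

\begin{theorem*}(Theorem \ref{main}).
For every scheme $X$ of finite type over $\ZZ$ there are a nonzero polynomial $P\in\ZZ[\LL]$ and finitely many polynomials $P_{n,d}\in\ZZ[\LL]$ such that
\[
P(\LL)\,[X]=\sum_{n,d}P_{n,d}(\LL)\,[H_{n,d}]\qquad\text{in }\bK.
\]
\end{theorem*}

The model for this statement is the theorem of Belkale and Brosnan \cite{BB} on graph hypersurfaces. Like them, we separate strata by varying a parameter, and we finish with the von Staudt constructions that underlie Mn\"ev's theorem \cite{Mnev}. Interpolation of this kind is also standard in counting complexity \cite{Valiant}. The new difficulty is that a graph can encode a matroid, whereas $H_{n,d}$ depends on two integers only. We therefore have to create new discrete parameters one after another. We show that the $\QQ(\LL)$-span of the $[H_{n,d}]$ contains the classes of the following loci.

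\begin{itemize}
\item Ideals with a given number of generators (Proposition \ref{generators}).
\item Spaces of $c$ forms of degree $k$, in sufficiently many variables, with a given number of linear syzygies (Proposition \ref{growth}).
\item Matrices of linear forms whose cokernel has a given Hilbert series (Proposition \ref{matrices}).
\item Linear presentations with $m$ marked lines of generators, where the Hilbert series of the quotient by each set of marked lines is given (Proposition \ref{marked}).
\end{itemize}

When there are no variables, the last loci are the realization spaces of matroids.

\section*{Part II (Applications)}

Following Higman, we call a function of the prime power $q$ \textit{PORC} if there is an integer $M\geq 1$ such that the function is a polynomial in $q$ on each invertible residue class modulo $M$. In particular, finitely many characteristics may be discarded.

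\begin{theorem*}(Theorem \ref{punctual}, Corollary \ref{global}, Theorem \ref{cohomology} and Corollary \ref{quot}).
There is an integer $d_0$ with the following properties.
\begin{itemize}
\item For each $d\geq d_0$ and all sufficiently large $n$, the class of $H_{n,d}$ over $\CC$ is not a polynomial in $\LL$, and $|H_{n,d}(\FF_q)|$ is not PORC.
\item For each sufficiently large $n$ there are $d,d'\leq d_0$ such that the classes of $\Hilb^d(\Af^n)$ and $\Hilb^d(\PP^n)$ over $\CC$ are not polynomials in $\LL$, and the number of ideals of codimension $d'$ in $\FF_q[x_1,\dots,x_n]$ is not PORC.
\item For each $d\geq d_0$ and all sufficiently large $n$, the space $\Hilb^d(\CC^n)$ has nonzero odd rational cohomology. So does the Quot scheme of length $d$ quotients of $\mathcal{O}_{\CC^n}^{\oplus r}$, for every $r\geq1$.
\end{itemize}
\end{theorem*}

\begin{remark}
The proof lets $n$ grow at several stages. We do not exhibit an explicit pair $(n,d)$, and we make no claim about a prescribed small dimension such as $n=3$.
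\end{remark}

\section{Part I (Universality)}

\begin{defn}(\textit{Grothendieck ring})\label{def-K}
Let $\bK$ be the abelian group generated by the classes $[X]$ of schemes of finite type over $\ZZ$, subject to two kinds of relations:
\begin{enumerate}
\item $[X]=[Y]+[X\setminus Y]$ for $Y\subset X$ closed;
\item $[X]=[Y]$ if there is a morphism $X\to Y$ which is bijective on geometric points.
\end{enumerate}
The product of schemes makes $\bK$ a ring; compare \cite{NS}. Put
\[
\bV=\bK\otimes_{\ZZ[\LL]}\QQ(\LL),\qquad
\bH=\operatorname{span}_{\QQ(\LL)}\{[H_{n,d}]: n,d\geq1\}\subset\bV .
\]
\end{defn}

A morphism as in (2) is bijective on $\FF_q$-points, and it is a piecewise isomorphism in characteristic zero. So point counting and base change to $\CC$ are well defined on $\bK$. Our goal is the equality $\bH=\bV$.

Constructible subsets of schemes of finite type have classes in $\bK$. We describe such sets by their points over an arbitrary field $F$. The following standard rule is used throughout. Suppose that the fibre of a morphism $X\to Y$ over each point $y$ is isomorphic, over the residue field of $y$, to the base change of one fixed $\Phi$. Then $[X]=[\Phi][Y]$. This follows by spreading out from the generic points of $Y$ and noetherian induction.

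We write $\gb{a}{b}\in\ZZ[\LL]$ for the class of the Grassmannian $\Gr(b,a)$, and put
\[
\iota_j(n)=\prod_{i=0}^{j-1}(\LL^n-\LL^i)\qquad(j,n\geq0).
\]
This is the class of the space of injective linear maps $F^j\to F^n$, and also of the space of surjective linear maps $F^n\to F^j$. It vanishes for $n<j$, and it has degree $jn$ for $n\geq j$. The degree of a rational function is the degree of its numerator minus that of its denominator.

\begin{lemma}(\textit{Interpolation})\label{interp}
Let $\bT\subset\bV$ be a $\QQ(\LL)$-subspace, and let $v_1,\dots,v_N\in\bV$. Let $f_1(\nu),\dots,f_N(\nu)\in\QQ(\LL)$ be defined and nonzero for all large integers $\nu$. Assume that
\[
|\deg f_i(\nu)-\deg f_j(\nu)|\to\infty\quad\text{as }\nu\to\infty,\qquad\text{for } i\neq j.
\]
If $\sum_i f_i(\nu)v_i\in\bT$ for infinitely many positive $\nu$, then every $v_i$ lies in $\bT$.
\end{lemma}

\begin{proof}
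Otherwise there is a linear functional $\lambda:\bV\to\QQ(\LL)$ which vanishes on $\bT$ but not on all the $v_i$. For large $\nu$ the nonzero terms $f_i(\nu)\lambda(v_i)$ have distinct degrees, so their sum is nonzero. This is a contradiction.
\end{proof}

\section{The number of generators of an ideal}

Let $S=F[x_1,\dots,x_n]$ and $\fm=(x_1,\dots,x_n)$. A point of $H_{n,d}$ is an $\fm$-primary ideal $I$ of colength $d$. Put $\mu(I)=\dim I/\fm I$, and let $H_{n,d}(\mu)$ be the locus where $\mu(I)=\mu$.

\begin{defn}(\textit{Nilpotent algebras})
Let $\cA_D$ be the set of commutative, associative, nilpotent multiplications on $F^D$. For such an algebra $R$, let $Z(R)$ be the space of symmetric bilinear forms $\beta$ on $R$ satisfying $\beta(xy,w)=\beta(x,yw)$. Let $\cA_D(e)\subset\cA_D$ be the locus where $\dim R/R^2=e$, and let $\cA_D(e;z)\subset\cA_D(e)$ be the locus where $\dim Z(R)=z$.
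\end{defn}

\begin{lemma}\label{mu-z}
Let $I\in H_{n,D+1}$ and $R=\fm/I$. Then $\mu(I)=\dim Z(R)+n-D$.
\end{lemma}

\begin{proof}
The space $(\fm/\fm I)^*$ has dimension $D+\mu(I)$. Map it to $Z(R)$ by sending $\varphi$ to the form $(\bar f,\bar g)\mapsto\varphi(fg)$. The kernel is $(\fm/\fm^2)^*$, which has dimension $n$. It remains to prove surjectivity.

Let $\beta\in Z(R)$. For nonconstant monomials $f,g$, the value $\beta(\bar f,\bar g)$ depends only on the product $fg$. Indeed, any two factorizations of a monomial into two nonconstant factors are connected by exchanging the factors and by moving one variable at a time from one factor to the other. Define $\varphi(fg)=\beta(\bar f,\bar g)$ and $\varphi(x_i)=0$, and extend linearly. The identity $\varphi(fg)=\beta(\bar f,\bar g)$ then holds for all $f,g\in\fm$. In particular $\varphi$ vanishes on $\fm I$.
\end{proof}

An ideal $I\in H_{n,D+1}$ together with a basis of $\fm/I$ is the same as an algebra $R\in\cA_D$ together with $n$ elements which span $R/R^2$. Therefore
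\begin{align}
[\GL_D]\,[H_{n,D+1}]&=\sum_{e}\LL^{n(D-e)}\iota_e(n)\,[\cA_D(e)],\label{HA}\\
[\GL_D]\,[H_{n,D+1}(z+n-D)]&=\sum_{e}\LL^{n(D-e)}\iota_e(n)\,[\cA_D(e;z)].\label{HAz}
\end{align}
The first identity is the stratification by embedding dimension, which is also used in \cite{GMMR}. The second uses Lemma \ref{mu-z}.

\begin{defn}(\textit{Algebras with products in a fixed subspace})
Let $V=F^e$ and $N=F^s$. Let $\cB(e,s)\subset\cA_{e+s}$ be the set of multiplications on $R=V\oplus N$ with $R^2\subset N$. We define three subsets.
\begin{enumerate}
\item $\cB(e,s;z)\subset\cB(e,s)$ is the locus where $\dim Z(R)=z$.
\item $\cB^a(e,s)\subset\cB(e,s)$ is the locus where $\dim(N\cap\Ann R)=a$.
\item $\cC^a(e,s)\subset\cB^a(e,s)$ is the locus where no nonzero element of $V$ annihilates $N$.
\end{enumerate}
Note that $\cC^a(e,s)$ is empty unless $e\leq s^2$ and $a\leq s$.
\end{defn}

Let $D=e+s$. Count in two ways the pairs consisting of $R\in\cA_D$ and a subspace of dimension $s$ which contains $R^2$. We obtain
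\begin{equation}\label{AB}
\begin{aligned}
\gb{D}{s}[\cB(e,s)]&=\sum_{e'\geq e}\gb{e'}{e}[\cA_D(e')],\\
\gb{D}{s}[\cB(e,s;z)]&=\sum_{e'\geq e}\gb{e'}{e}[\cA_D(e';z)].
\end{aligned}
\end{equation}
For fixed $D$ these systems are triangular with nonzero diagonal entries. So is \eqref{HA}, because $\iota_e(n)=0$ exactly when $e>n$. Hence
\begin{equation}\label{spans}
\operatorname{span}\{[H_{n,D+1}]\}_{n\geq1}
=\operatorname{span}\{[\cA_D(e)]\}_{e}
=\operatorname{span}\{[\cB(e,D-e)]\}_{e}.
\end{equation}

The next lemma produces the first new parameter.

\begin{lemma}\label{core-algebra}
For all $e,s,a\geq0$,
\begin{equation}\label{BC}
[\cB^a(e,s)]=\sum_{j=0}^{s^2}\gb{e}{j}\,\LL^{a\left(\binom{e+1}{2}-\binom{j+1}{2}\right)}\,[\cC^a(j,s)].
\end{equation}
Moreover $[\cB^a(e,s)]\in\bH$.
\end{lemma}

\begin{proof}
For $R\in\cB^a(e,s)$ put $V_0=\{v\in V: vN=0\}$, and let $j$ be its codimension in $V$. The choice of $V_0$ contributes the factor $\gb{e}{j}$. Fix $V_0$ and a complement $V'$.

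The subspace $R'=V'\oplus N$ is a subalgebra. Since $V_0N=0$, we have $N\cap\Ann R=N\cap\Ann R'$. Call this space $N_0$. Thus $R'\in\cC^a(j,s)$. For $v_0\in V_0$ and $x,y\in R$ we have $(v_0x)y=v_0(xy)=0$, so $V_0V\subset N_0$.

Conversely, start with $R'\in\cC^a(j,s)$. Set $V_0N=0$, and choose the products between $V_0$ and $V$ arbitrarily in $N_0$, subject to commutativity. Every triple product with a factor in $V_0$ then vanishes, in either bracketing. So the result is associative and nilpotent. The choices form an affine space of dimension $a\bigl(\binom{e+1}{2}-\binom{j+1}{2}\bigr)$. This proves \eqref{BC}.

Now fix $s$ and sum \eqref{BC} over $a$. The left side becomes $[\cB(e,s)]$, which lies in $\bH$ by \eqref{spans}. For $e\geq s^2$ the coefficient of $[\cC^a(j,s)]$ has degree
\[
a\tbinom{e+1}{2}+je+(\text{a constant independent of }e).
\]
For distinct pairs $(a,j)$ these degrees differ by a nonconstant polynomial in $e$. Lemma \ref{interp} gives $[\cC^a(j,s)]\in\bH$ for all $a$ and $j$. By \eqref{BC}, each $[\cB^a(e,s)]$ lies in $\bH$.
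\end{proof}

\begin{prop}\label{generators}
For all $n,d,\mu$ we have $[H_{n,d}(\mu)]\in\bH$.
\end{prop}

\begin{proof}
Let $h\geq0$. Consider the pairs consisting of $R\in\cB(e,s+h)$ and an $h$-dimensional subspace $Q\subset N\cap\Ann R$. Fix $Q$ and a complement to it in $N$. Then $R$ is the same as an algebra $\bar R=R/Q\in\cB(e,s)$ together with an element of $Z(\bar R)\otimes Q$, which gives the $Q$-component of the product. Counting the pairs in two ways gives
\[
\sum_a\gb{a}{h}[\cB^a(e,s+h)]=\gb{s+h}{h}\sum_z\LL^{hz}\,[\cB(e,s;z)].
\]
The left side lies in $\bH$ by Lemma \ref{core-algebra}. Letting $h\to\infty$, Lemma \ref{interp} gives $[\cB(e,s;z)]\in\bH$ for all $e,s,z$. The second system in \eqref{AB} then gives $[\cA_D(e;z)]\in\bH$. The proposition follows from \eqref{HAz}.
\end{proof}

\section{Linear presentations}

Let $S_j\subset S$ be the space of forms of degree $j$, and put $\sigma_j=\dim S_j=\binom{n+j-1}{j}$. As a function of $n$, this is a polynomial of degree $j$.

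\subsection*{Ideals with many generators}

Berman \cite{Berman} showed that, for a given colength, the largest number of generators is attained by an ideal lying between two consecutive powers of $\fm$. We need a stability version of this fact. It rests on three weak forms of Macaulay's growth bound.

\begin{lemma}\label{macaulay}
Let $W\subset S_j$ have dimension $a$ and codimension $b$. Put $\theta_j=\frac{n+j}{j+1}=\sigma_{j+1}/\sigma_j$. Then:
\begin{enumerate}
\item $\dim S_1W\geq\theta_j a$, or equivalently $\codim S_1W\leq\theta_j b$;
\item $\dim S_1W\geq na-\binom a2$;
\item $\codim S_1W\leq\binom{b+1}{2}$, if $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $W$ by its space of initial monomials does not increase $\dim S_1W$. So we may assume that $W$ is spanned by monomials.

For (1), give a pair of monomials $(f,x_if)$ with $f\in W$ a weight equal to the exponent of $x_i$ in $x_if$. The pairs with a given first entry have total weight $n+j$. Those with a given second entry have total weight at most $j+1$.

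For (2), each monomial of degree $j$ has $n$ multiples of degree $j+1$, and two distinct monomials share at most one of them.

For (3), a monomial of degree $j+1$ outside $S_1W$ has all its divisors of degree $j$ outside $W$. Either it is the least common multiple of two such divisors, or it is a power of one variable and is determined by its only such divisor.
\end{proof}

\begin{lemma}(\textit{Stability})\label{stability}
Fix $c\geq0$ and $k\geq1$. Put $C=2c(k+1)(k+2)$, and assume $n>C^2+C+1$. Let $I$ be an $\fm$-primary ideal of colength $\sigma_0+\dots+\sigma_k-c$ such that
\[
\mu(I)\geq\sigma_{k+1}+c-cn .
\]
Then $\fm^{k+1}\subset I\subset\fm^k$.
\end{lemma}

\begin{proof}
Let $I^*=\bigoplus_j I^*_j$ be the ideal of lowest degree forms of $I$. Let $a_j$ and $b_j$ be the dimension and codimension of $I^*_j$ in $S_j$; note that $a_0=0$. Put
\[
A=\sum_{j\leq k}a_j,\qquad B=\sum_{j>k}b_j .
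\]
The ideals $I$ and $I^*$ have the same colength, so $A-B=c$. Lifts of generators of $I^*$ generate $I$ locally at $\fm$. Hence
\begin{align*}
\mu(I)&\leq\sum_{j\geq0}\bigl(a_{j+1}-\dim S_1I^*_j\bigr)\\
&=\sigma_{k+1}+A-B-\sum_{j\leq k}\dim S_1I^*_j+\sum_{j>k}\codim S_1I^*_j .
\end{align*}
The hypothesis therefore gives
\begin{equation}\label{defect}
\sum_{j\leq k}\dim S_1I^*_j-\sum_{j>k}\codim S_1I^*_j\leq cn .
\end{equation}

The numbers $\theta_j$ decrease with $j$, and $B\leq A$. By Lemma \ref{macaulay}(1), the left side of \eqref{defect} is at least
\[
A\theta_k-B\theta_{k+1}\geq A(\theta_k-\theta_{k+1})=\frac{A(n-1)}{(k+1)(k+2)} .
\]
Since $n\geq2$, we get $B\leq A\leq C$.

By parts (2) and (3) of Lemma \ref{macaulay}, the left side of \eqref{defect} is now at least $An-C^2-C$. As $n>C^2+C$, this forces $A\leq c$. Hence $B=0$, which means $\fm^{k+1}\subset I$. Finally, if $a_j\neq0$ for some $j<k$, then $A\geq a_{j+1}\geq n>C$, which is impossible. So $I\subset\fm^k$.
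\end{proof}

\begin{prop}\label{growth}
Let $G(n,k,c,w)\subset\Gr(c,S_k)$ be the locus of subspaces $W$ with $\dim S_1W=w$. Fix $c\geq0$ and $k\geq1$. Then $[G(n,k,c,w)]\in\bH$ for all sufficiently large $n$ and all $w$.
\end{prop}

\begin{proof}
The locus is empty unless $w\leq cn$, so assume this. The ideal $I=W+\fm^{k+1}$ has colength $d=\sigma_0+\dots+\sigma_k-c$. Moreover $\fm I=S_1W+\fm^{k+2}$, so $\mu(I)=\sigma_{k+1}+c-\dim S_1W$. By Lemma \ref{stability}, the morphism $W\mapsto W+\fm^{k+1}$ is a bijection from $G(n,k,c,w)$ onto $H_{n,d}(\sigma_{k+1}+c-w)$ for large $n$. Now apply Proposition \ref{generators}.
\end{proof}

\subsection*{Hilbert series of cokernels}

\begin{defn}(\textit{$K$-polynomial})
For a finitely generated graded $S$-module $N$ in nonnegative degrees, put
\[
\kappa(N)=(1-t)^n\sum_{j\geq0}(\dim N_j)\,t^j\in\ZZ[t].
\]
For an $r\times c$ matrix $M$ of linear forms, let $\kappa(M)$ be the $K$-polynomial of the cokernel of $M:S(-1)^c\to S^r$.
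\end{defn}

The $K$-polynomial is additive in exact sequences, and it is unchanged when $N$ is replaced by the $S[x]$-module $N[x]$. It is divisible by $(1-t)^h$ if the support of $N$ has codimension at least $h$. If the columns of $M$ span a vector space of dimension $c'$, then $\kappa(M)=r-c't+\cdots$.

The entries of $M$ define a linear map $\alpha_M:F^{rc}\to S_1$. Up to a linear change of coordinates, $M$ is obtained by adjoining variables to a matrix over $\Sym(F^{rc}/\ker\alpha_M)$. So $\kappa(M)$ depends only on the subspace $\ker\alpha_M$, and not on $n$.

By generic freeness for graded modules \cite[Theorem 14.4]{Eis} and noetherian induction, $\kappa$ is a constructible function with finitely many values on the affine space over $\ZZ$ of all such matrices in $n$ variables. Taking $n=rc$, we conclude:
\begin{equation}\label{finite}
\begin{gathered}
\text{for fixed $r$ and $c$, only finitely many polynomials $\kappa(M)$ occur,}\\
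\text{over all fields and in all numbers of variables.}
\end{gathered}
\end{equation}

\begin{prop}\label{matrices}
For all $n,r,c\geq0$ and $\kappa\in\ZZ[t]$, the set of $r\times c$ matrices $M$ of linear forms in $n$ variables with $\kappa(M)=\kappa$ has its class in $\bH$.
\end{prop}

\begin{proof}
Fix $r$ and $c$. Let $\Gamma(j,\kappa)$ be the constructible set of subspaces of codimension $j$ in $F^{rc}$ which occur as $\ker\alpha_M$ for a matrix with $\kappa(M)=\kappa$. For every $n\geq0$, the class in question is $\sum_j\iota_j(n)[\Gamma(j,\kappa)]$. So it suffices to prove that $[\Gamma(j,\kappa)]\in\bH$.

Using \eqref{finite}, choose $k\geq1$ larger than the degrees of all the polynomials $\kappa(M)$. Consider
\[
\Omega_n=\{(M,f): f\in S_k^{\,c},\ Mf=0\}.
\]

First project to $f$. Let $W$ be the span of the entries of $f$, and put $c'=\dim W$ and $w=\dim S_1W$. Each row of $M$ ranges over the kernel of the surjection $S_1^{\,c}\to S_1W$. Hence
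\[
[\Omega_n]=\sum_{c'\leq c}\sum_w\iota_{c'}(c)\,\LL^{r(cn-w)}\,[G(n,k,c',w)].
\]
By Proposition \ref{growth}, this lies in $\bH$ for all large $n$.

Next project to $M$. If $\kappa(M)=\sum_i\kappa_it^i$, then the cokernel of $M$ has dimension $\sum_i\kappa_i\sigma_{k+1-i}$ in degree $k+1$. Hence
\[
[\Omega_n]=\LL^{c\sigma_k-r\sigma_{k+1}}\sum_{j,\kappa}\iota_j(n)\,\LL^{\sum_i\kappa_i\sigma_{k+1-i}}\,[\Gamma(j,\kappa)].
\]
Apart from the common factor, the coefficient of $[\Gamma(j,\kappa)]$ has degree $jn+\sum_i\kappa_i\sigma_{k+1-i}$. By the choice of $k$, the $\sigma_{k+1-i}$ which appear are polynomials in $n$ of distinct degrees, all at least $2$. So for distinct pairs $(j,\kappa)$ the degrees differ by a nonconstant polynomial in $n$. Lemma \ref{interp} finishes the proof.
\end{proof}

\section{Marked presentations}

In this section $E=F^r$ and $V=S_1$. We allow $n=0$, in which case $S=F$. We write $[m]=\{1,\dots,m\}$.

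\begin{defn}(\textit{Marked presentations})
An \textit{$m$-marked presentation} consists of a subspace $K\subset E\otimes V$ and lines $\ell_1,\dots,\ell_m\subset E$. For $J\subset[m]$ put
\[
N_J=(E\otimes S)\Big/\Bigl(SK+\sum_{j\in J}\ell_j\otimes S\Bigr).
\]
The \textit{type} of the marked presentation is the family $(\kappa(N_J))_{J\subset[m]}$. For a family of polynomials $\bk=(\kappa_J)_{J\subset[m]}$, let $X(n,r,m;\bk)$ be the constructible set of $m$-marked presentations of type $\bk$.
\end{defn}

We shall prove by induction on $m$ that these sets have their classes in $\bH$. The idea is to let many new variables annihilate the last line. That line can then be recovered from $K$, so the marking can be forgotten.

\subsection*{Stabilization}

Consider an $(m+1)$-marked presentation. Write $\ell=\ell_{m+1}$, and $J^+=J\cup\{m+1\}$ for $J\subset[m]$. Its \textit{stabilization} is obtained by adjoining a variable $x$ and replacing $K$ by $K\oplus(\ell\otimes x)$. This replaces $N_{J^+}$ by $N_{J^+}[x]$, and it replaces $N_J$ by
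\[
N_J\oplus xN_{J^+}\oplus x^2N_{J^+}\oplus\cdots .
\]
Therefore $u$ stabilizations change the type $\bk$ into the type $\bk^{(u)}$ given by
\begin{equation}\label{shift}
\kappa^{(u)}_{J^+}=\kappa_{J^+},\qquad
\kappa^{(u)}_J=\kappa_{J^+}+(1-t)^u(\kappa_J-\kappa_{J^+})\qquad(J\subset[m]).
\end{equation}
The map $\bk\mapsto\bk^{(u)}$ is injective.

For the next two lemmas, fix $n,r,m$ and $\bk$ such that $X(n,r,m+1;\bk)$ is nonempty. For $u\geq0$ put
\[
X_u=X(n+u,r,m+1;\bk^{(u)}),\qquad
Y_u=X\bigl(n+u,r,m;(\kappa^{(u)}_J)_{J\subset[m]}\bigr).
\]
Write $\kappa_\emptyset=r-ct+\cdots$ and $\kappa_{\emptyset^+}=(r-1)-bt+\cdots$. By \eqref{shift}, at every point of $X_u$ we have $\dim K=c+u$, and the image $\bar K$ of $K$ in $(E/\ell)\otimes V$ has dimension $b$. Hence
\[
K\cap(\ell\otimes V)=\ell\otimes V_1,
\]
where $V_1\subset V$ has codimension $p=n-c+b$. The numbers $b$ and $p$ do not depend on $u$. Since $X_0$ is nonempty, $0\leq p\leq n$.

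\begin{lemma}\label{polynomial}
There are finitely many $v_i\in\bV$ such that $[X_u]=\sum_{i\geq0}\LL^{iu}v_i$ for all $u\geq0$.
\end{lemma}

\begin{proof}
At the cost of a factor $[\PP^{r-1}]$, fix $\ell=Fe_1$ and write $E=\ell\oplus E'$. Choose a basis of $\bar K\subset E'\otimes V$ and an isomorphism $V/V_1\cong F^p$. These choices multiply the class by $[\GL_b][\GL_p]$. With these choices, $K$ is described by three pieces of data:
\begin{itemize}
\item a linear map $\alpha:F^{(r-1)b}\to V$, which lists the coordinates of the basis vectors $\bar k_1,\dots,\bar k_b$ of $\bar K$;
\item a surjection $\beta:V\to F^p$, with kernel $V_1$;
\item vectors $g_1,\dots,g_b\in F^p$.
\end{itemize}
Namely, $K$ is spanned by $\ell\otimes\ker\beta$ and the vectors $\bar k_i+e_1\otimes\tilde g_i$, where $\beta(\tilde g_i)=g_i$. Conversely, any such data, together with lines $\ell_1,\dots,\ell_m$, define a marked presentation. If its type is $\bk^{(u)}$, then the $\bar k_i$ are linearly independent, so the data arise in the way just described.

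Define the \textit{core} of the data to be the tuple
\[
(\ell_1,\dots,\ell_m,\ g_1,\dots,g_b,\ A=\ker\alpha,\ \gamma=\beta\alpha).
\]
Such tuples, with $A\subset\ker\gamma$, form a scheme of finite type which does not depend on $u$. Put $w=\codim A$ and $\rho=\operatorname{rank}\gamma$.

Fix a core and put $n'=n+u$, so that $n'\geq p$. To realize the core in $n'$ variables, we choose $\beta$, and then an injective lift $F^{(r-1)b}/A\to V$ of $\gamma$. On $\ker\gamma/A$ the lift is an injection into $\ker\beta$. On a complement it is an arbitrary lift. So the realizations have class
\begin{equation}\label{realize}
\iota_p(n')\;\iota_{w-\rho}(n'-p)\;\LL^{(n'-p)\rho}.
\end{equation}
This formula holds for every $u\geq0$, including those for which there is no realization. It is a polynomial in $\LL^u$ with coefficients in $\QQ(\LL)$.

When realizations exist, they form a single $\GL(V)$-orbit. Indeed, $\GL(V)$ is transitive on the maps $\beta$, and the stabilizer $\GL(\ker\beta)\ltimes\Hom(F^p,\ker\beta)$ is transitive on the injective lifts. Moreover, stabilization extends $\beta$ by $\beta(x)=0$, so it preserves the core. Hence any two realizations of one core become isomorphic after stabilization to a common number of variables.

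Since \eqref{shift} is injective on types, the condition that a realization in $n+u$ variables has type $\bk^{(u)}$ depends only on the core, and not on $u$. Every core is realized once $n+u\geq p+(r-1)b$. By Chevalley's theorem, the cores which satisfy the condition form a constructible set. Stratify this set by $(w,\rho)$, multiply the class of each stratum by \eqref{realize}, and add. The lemma follows.
\end{proof}

\subsection*{Recovering the last line}

\begin{lemma}\label{forget}
For all sufficiently large $u$, the morphism $X_u\to Y_u$ which forgets $\ell$ is bijective on geometric points.
\end{lemma}

\begin{proof}
Let $F$ be algebraically closed. The bounds on $u$ below do not depend on $F$.

Suppose that two distinct lines $\ell,\ell'$ extend the same point of $Y_u$. Then $K\cap(\ell\otimes V)$ and $K\cap(\ell'\otimes V)$ have codimension $b$ in $K$, and their intersection is zero. So $c+u\leq2b$. This proves injectivity for $u>2b$.

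For surjectivity we first fix some constants. By \eqref{finite}, there is a nondecreasing function $\delta:\ZZ_{\geq0}\to\ZZ_{\geq0}$ such that $\deg\kappa(M)\leq\delta(h)$ for every matrix $M$ of linear forms with at most $r$ rows and at most $h$ columns. We enlarge $\delta$ so that also $\deg\kappa_{J^+}\leq\delta(0)$ for all $J\subset[m]$. Put
\[
h_0=0,\qquad h_{i+1}=2h_i+\delta(h_i)+r,
\]
and assume $u>\delta(h_r)$.

Let $(K,\ell_1,\dots,\ell_m)\in Y_u$. A covector $y\in E^*$ defines a contraction $y:K\to V$. Choose a sequence of linearly independent covectors $y_1,\dots,y_i$, of maximal length $i\geq0$, such that
\[
\dim y_j(K)\leq h_j-h_{j-1}\qquad(1\leq j\leq i).
\]
Let $U\subset E$ be their common kernel, and put $K_U=K\cap(U\otimes V)$. Then $K_U$ has codimension at most $h_i$ in $K$. By maximality, every $y\in E^*$ with $y|_U\neq0$ satisfies $\dim y(K)>h_{i+1}-h_i$. Hence
\begin{equation}\label{large-rank}
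\dim y(K_U)>\delta(h_i)+r\qquad\text{for all }0\neq y\in U^*.
\end{equation}

Consider the module $P=(U\otimes S)/SK_U$. A point $\xi\in V^*$ lies in its support exactly when $\xi$ vanishes on $y(K_U)$ for some $0\neq y\in U^*$. So the support is a union of linear spaces, indexed by a projective space of dimension less than $r$. By \eqref{large-rank}, it is empty or has codimension greater than $\delta(h_i)$.

For $J\subset[m]$, let $N_J'$ be the quotient of $N_J$ by the submodule generated by $U$. That submodule is a quotient of $P$. Together with \eqref{shift} and the choice of $u$, this gives
\[
\kappa(N'_J)\equiv\kappa(N_J)=\kappa_J^{(u)}\equiv\kappa_{J^+}\pmod{(1-t)^{\delta(h_i)+1}}.
\]
The module $N'_J$ is generated by $E/(U+\sum_{j\in J}\ell_j)$. Its relations are the image of $K$, which has dimension at most $h_i$. So $\kappa(N'_J)$ and $\kappa_{J^+}$ both have degree at most $\delta(h_i)$. The congruence is therefore an equality:
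\[
\kappa(N'_J)=\kappa_{J^+}\qquad\text{for all }J\subset[m].
\]
Taking $J=\emptyset$ and $t=0$ gives $\dim E/U=r-1$. Thus $U$ is a line, and $(K,\ell_1,\dots,\ell_m,U)$ is a point of $X_u$.
\end{proof}

\begin{prop}\label{marked}
For all $n,r,m\geq0$ and all types $\bk$ we have $[X(n,r,m;\bk)]\in\bH$.
\end{prop}

\begin{proof}
We use induction on $m$, and may assume that the set is nonempty. For $m=0$, the polynomial $\kappa_\emptyset$ determines $c=\dim K$. The $r\times c$ matrices $M$ with $\kappa(M)=\kappa_\emptyset$ are exactly the bases of the subspaces $K$ in question. So the claim follows from Proposition \ref{matrices}, after division by $[\GL_c]$.

Assume the claim for $m$ lines, and consider $X_0=X(n,r,m+1;\bk)$. By Lemma \ref{forget}, $[X_u]=[Y_u]\in\bH$ for all large $u$. By Lemma \ref{interp}, all the coefficients $v_i$ of Lemma \ref{polynomial} lie in $\bH$. Therefore $[X_0]=\sum_iv_i\in\bH$.
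\end{proof}

\subsection*{Configurations of points}

\begin{theorem}\label{main}
We have $\bH=\bV$. Equivalently, for every scheme $X$ of finite type over $\ZZ$ there is a nonzero $P\in\ZZ[\LL]$ such that $P(\LL)[X]$ is, in $\bK$, a $\ZZ[\LL]$-linear combination of the classes $[H_{n,d}]$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{marked} with $n=0$ and $r=3$. Then $K=0$ and $\kappa(N_J)=3-\dim\sum_{j\in J}\ell_j$. So $\bH$ contains the class of every subset of $(\PP^2)^m$ obtained by prescribing the ranks of all subsets of the $m$ points. Taking disjoint unions, $\bH$ contains the class of every subset defined by requiring or forbidding certain coincidences and collinearities.

The rest is the classical von Staudt construction, which we include for completeness. By additivity we may assume that $X$ is affine. After introducing auxiliary coordinates, $X$ is defined in an affine space by equations of the forms
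\[
x_i=1,\qquad x_ix_j=x_k,\qquad x_i+x_j=x_k,
\]
where the indices need not be distinct. Put
\[
a(x)=[1:-x:0],\qquad b(x)=[0:1:-x],\qquad c(x)=[1:0:-x].
\]
The points $a(x),b(y),c(w)$ are collinear if and only if $w=xy$.

Begin with three noncollinear points $e_1,e_2,e_3$, and with points $a_0\in\langle e_1,e_2\rangle$ and $b_0\in\langle e_2,e_3\rangle$ which differ from all the $e_i$. The group $\PGL_3$ acts simply transitively on these data. We normalize them so that the $e_i$ are the coordinate points, $a_0=a(1)$ and $b_0=b(1)$.

For each variable $x_i$, $i\geq1$, introduce points
\[
a_i\in\langle e_1,e_2\rangle\setminus\{e_2\},\qquad
b_i\in\langle e_2,e_3\rangle\setminus\{e_3\},\qquad
c_i\in\langle e_1,e_3\rangle\setminus\{e_3\}.
\]
Require the triples $(a_i,b_0,c_i)$ and $(a_0,b_i,c_i)$ to be collinear. This says that $(a_i,b_i,c_i)=(a(x_i),b(x_i),c(x_i))$ for a unique scalar $x_i$. We impose the equations as follows.
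\begin{itemize}
\item For $x_i=1$, require $a_i=a_0$.
\item For $x_ix_j=x_k$, require $(a_i,b_j,c_k)$ to be collinear.
\item For $x_i+x_j=x_k$, introduce a point $p$ and require $(p,a_i,e_3)$, $(p,c_j,e_2)$ and $(p,b_0,c_k)$ to be collinear. The first two conditions force $p=[1:-x_i:-x_j]$. The third then reads $x_i+x_j=x_k$.
\end{itemize}
The natural morphism from $\PGL_3\times X$ to the resulting set of configurations is bijective on geometric points. Hence $[\PGL_3][X]\in\bH$. Since $[\PGL_3]$ is a nonzero polynomial in $\LL$, we get $[X]\in\bH$.
\end{proof}

\section{Part II (Applications)}

We first show that a linear condition which fails for one scheme fails for most punctual Hilbert schemes.

\begin{prop}\label{most}
Let $\bT\subsetneq\bV$ be a proper $\QQ(\LL)$-subspace. There is an integer $d_0$ such that, for each $d\geq d_0$, we have $[H_{n,d}]\in\bT$ for at most $d-1$ values of $n\geq1$.
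\end{prop}

\begin{proof}
By Theorem \ref{main} and \eqref{spans}, some $[\cB(e,s)]$ lies outside $\bT$. Fix this $s$. By \eqref{BC}, some $[\cC^a(j,s)]$ lies outside $\bT$. Apply Lemma \ref{interp} to the sum of \eqref{BC} over $a$, as in the proof of Lemma \ref{core-algebra}. It shows that $[\cB(e,s)]\notin\bT$ for all large $e$. By \eqref{spans}, for every large $D$ some class $[\cA_D(e)]$ lies outside $\bT$.

Fix such a $D$. Choose a linear functional $\lambda$ which vanishes on $\bT$ but not on that class. By \eqref{HA}, $[\GL_D]\,\lambda([H_{n,D+1}])$ is the value at $y=\LL^n$ of the polynomial
\[
\sum_e\lambda([\cA_D(e)])\;y^{D-e}\prod_{i=0}^{e-1}(y-\LL^i)\in\QQ(\LL)[y].
\]
Its nonzero summands vanish to distinct orders at $y=0$, so it is not the zero polynomial. Its degree is at most $D$, so it has at most $D$ roots. Put $d=D+1$.
\end{proof}

\subsection*{Classes and point counts}

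For a complex variety $Y$, let $E(Y)\in\ZZ[u,v]$ be its Hodge--Deligne polynomial, formed with compactly supported cohomology. It is additive and multiplicative, and $E(\Af^1)=uv$. If $E(Y)\notin\ZZ[uv]$, then the class of $Y$ is not a polynomial in $\LL$.

\begin{theorem}\label{punctual}
There is an integer $d_0$ such that, for each $d\geq d_0$, each of the following statements holds for all but at most $d-1$ values of $n\geq1$.
\begin{enumerate}
\item $E(H_{n,d})\notin\ZZ[uv]$.
\item The function $q\mapsto|H_{n,d}(\FF_q)|$ is not PORC.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be the elliptic curve $y^2=x^3-x$ over $\ZZ[1/2]$.

For (1), extend $E$ to a map $\bV\to\QQ(u,v)$, and let $\bT$ be the preimage of $\QQ(uv)$. This subspace is proper, because $E(X)=1-u-v+uv$. Apply Proposition \ref{most}.

For (2), note that counting $\FF_p$-points attaches to each element of $\bV$ a function on sufficiently large primes $p$. Let $\bT$ consist of the elements for which, for some modulus, this function agrees on each residue class with a rational function of $p$, for large $p$. This is a subspace, and it contains the class of every scheme with a PORC count. By Proposition \ref{most}, it suffices to show that $[X]\notin\bT$.

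Put $a_p=p+1-|X(\FF_p)|$. We have $|a_p|\leq2\sqrt p$, so $[X]\in\bT$ would force $a_p$ to be bounded. For $p\equiv1\pmod4$, Gauss's formula gives $a_p=\pm2a$, where $p=a^2+b^2$ with $a$ odd. Bounded values of $a$ would leave only $O(\sqrt N)$ such primes up to $N$. This contradicts the prime number theorem for arithmetic progressions.
\end{proof}

\begin{cor}\label{global}
Let $d_0$ be as in Theorem \ref{punctual}. For each sufficiently large $n$ there are $d,d'\leq d_0$ with the following properties.
\begin{enumerate}
\item Let $Y$ be a smooth quasi-projective complex variety of dimension $n$ with $E(Y)\in\ZZ[uv]$, for example $\Af^n$ or $\PP^n$. Then $E(\Hilb^d(Y))\notin\ZZ[uv]$.
\item The number of ideals of codimension $d'$ in $\FF_q[x_1,\dots,x_n]$ is not PORC.
\end{enumerate}
\end{cor}

\begin{proof}
Let $H_{n,0}$ be a point. For (1), let $d\leq d_0$ be minimal with $E(H_{n,d})\notin\ZZ[uv]$. Write
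\[
\sum_{l\geq0}E(H_{n,l})T^l=\prod_{i,j\geq0,\ k\geq1}(1-u^iv^jT^k)^{-a_{ijk}},\qquad E(Y)=\sum_he_h(uv)^h,
\]
with integers $a_{ijk}$ and $e_h$. By the formula of Cheah \cite{Cheah} (see also \cite{GLM}),
\[
\sum_{l\geq0}E(\Hilb^l(Y))T^l=\prod_{h,i,j,k}(1-u^{i+h}v^{j+h}T^k)^{-e_ha_{ijk}}.
\]
By minimality of $d$, we have $a_{ijk}=0$ whenever $i\neq j$ and $k<d$. Hence
\[
E(\Hilb^d(Y))-E(Y)E(H_{n,d})\in\ZZ[uv].
\]
Since $E(Y)$ is a nonzero element of $\ZZ[uv]$, statement (1) follows.

For (2), let $d'\leq d_0$ be minimal such that $|H_{n,d'}(\FF_q)|$ is not PORC. Let $\nu_j(q)\in\QQ[q]$ be the number of closed points of degree $j$ of $\Af^n$ over $\FF_q$. Primary decomposition gives
\[
\sum_{l\geq0}|\Hilb^l(\Af^n)(\FF_q)|\,T^l=\prod_{j\geq1}\Bigl(\sum_{l\geq0}|H_{n,l}(\FF_{q^j})|\,T^{jl}\Bigr)^{\nu_j(q)}.
\]
The PORC functions form a $\QQ$-algebra which is stable under the substitutions $q\mapsto q^j$. So the coefficient of $T^{d'}$ is $q^n|H_{n,d'}(\FF_q)|$ plus a PORC function. If this coefficient were PORC, then $|H_{n,d'}(\FF_q)|$ would be a rational function of $q$ on each invertible residue class for some modulus. A rational function over $\QQ$ which takes integer values at infinitely many integers is a polynomial. So $|H_{n,d'}(\FF_q)|$ would be PORC, a contradiction.
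\end{proof}

\subsection*{Cohomology}

From now on we work over $\CC$, and cohomology has rational coefficients. We use two known results.

The first is Totaro's theorem \cite{Totaro} that the inclusion $H_{n,d}(\CC)\subset\Hilb^d(\CC^n)$ is a homotopy equivalence. It therefore induces an isomorphism of mixed Hodge structures on cohomology.

The second is the localization theorem \cite{Hsiang}. If a torus $T$ acts on a complex variety $Y$, then the restriction $H^*_T(Y)\to H^*_T(Y^T)$ becomes an isomorphism after inverting the nonzero elements of $H^*(BT)$.

\begin{theorem}\label{cohomology}
Let $X$ be a smooth projective complex variety which can be defined over $\overline{\QQ}$, and let $\Lambda$ be a simple Hodge substructure of $H^*(X)$. There is an integer $d_0$ such that, for each $d\geq d_0$, each of the following statements holds for all but at most $d-1$ values of $n\geq1$.
\begin{enumerate}
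\item A Tate twist of $\Lambda$ is a subquotient of $H^*(\Hilb^d(\CC^n))$.
\item $H^{\mathrm{odd}}(\Hilb^d(\CC^n))\neq0$. In particular, the cohomology ring is not generated by Chern classes of tautological bundles.
\end{enumerate}
\end{theorem}

\begin{proof}
For a complex variety $Y$, let $m_{ij}(Y)$ be the multiplicity of $\Lambda(-j)$ as a composition factor of the mixed Hodge structure $H^i_c(Y)$. Put
\[
\lambda(Y)=\sum_{i,j}(-1)^im_{ij}(Y)\,\LL^j .
\]
This invariant is additive, and $\lambda(Y\times\Af^1)=\LL\lambda(Y)$. So it defines a linear functional $\lambda:\bV\to\QQ(\LL)$.

Spread out a model of $X$ over a number field to a scheme $\mathcal X$ of finite type over $\ZZ$. Its complex fibre is a disjoint union of conjugates of $X$, so it is smooth and projective. By purity, the twists of $\Lambda$ occur in its cohomology only in degrees of one parity. Hence $\lambda([\mathcal X])\neq0$. Apply Proposition \ref{most} to $\bT=\ker\lambda$. Since $H_{n,d}$ is projective, $H^*_c(H_{n,d})=H^*(H_{n,d})$, and Totaro's theorem gives (1).

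For (2), put $Y=H_{n,d}$ and suppose that $H^{\mathrm{odd}}(Y)=0$. Let $T=(\CC^*)^n$ act by scaling the coordinates. The fixed points are the monomial ideals, so $Y^T$ is finite. The Leray spectral sequence of the Borel construction degenerates for reasons of parity. So $H^*_T(Y)$ is free over $H^*(BT)$, and it surjects onto $H^*(Y)$. By localization, it also injects into $H^*_T(Y^T)$.

Both maps are morphisms of mixed Hodge structures \cite{Deligne}, and $H^{2i}_T(Y^T)$ is pure of type $(i,i)$. Hence $H^{2i}(Y)$ is pure of type $(i,i)$ for all $i$. By (1), applied to $H^1$ of an elliptic curve over $\QQ$, this can happen for at most $d-1$ values of $n$ once $d$ is large. Totaro's theorem now gives (2).
\end{proof}

\begin{cor}\label{quot}
Suppose that $(n,d)$ satisfies statement (2) of Theorem \ref{cohomology}. Then, for every $r\geq1$, the Quot scheme $Q=\Quot_{\CC^n}(\mathcal O^{\oplus r},d)$ of quotients of length $d$ has nonzero odd cohomology.
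\end{cor}

\begin{proof}
Let $T=(\CC^*)^r$ rescale the summands of $\mathcal O^{\oplus r}$. A fixed quotient is a direct sum of quotients of the summands. So, as observed by Bifet \cite{Bifet},
\[
Q^T=\coprod_{d_1+\dots+d_r=d}\ \prod_{i=1}^r\Hilb^{d_i}(\CC^n).
\]
If $H^{\mathrm{odd}}(Q)=0$, then $H^{\mathrm{odd}}_T(Q)=0$. Localization preserves parity, so $H^{\mathrm{odd}}(Q^T)=0$. This is impossible, because $\Hilb^d(\CC^n)$ is open and closed in $Q^T$.
\end{proof}

\end{document}
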